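\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Zl}{\mathbb{Z}_{(\ell)}}
\newcommand{\cone}{\mathbb{B}}
\newcommand{\dbar}{\overline{\partial}}

\begin{document}

\title[Large multiples of Betti diagrams]{Large Multiples of Betti Diagrams and the Conjecture of Eisenbud, Fl{\o}ystad and Weyman}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, with finitely many exceptions on each ray, which points of the Boij-S\"oderberg cone are Betti diagrams of graded modules. The expansion of a diagram into a chain of pure diagrams falls into \emph{blocks}. The blocks of a Betti diagram have integer entries, and if a diagram has integral blocks, then all its sufficiently large integer multiples are Betti diagrams. This holds over any field. The case of a pure diagram proves a conjecture of Eisenbud, Fl{\o}ystad and Weyman.
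\end{abstract}

\maketitle

\section{Introduction}

The graded Betti numbers of modules over a polynomial ring are well understood up to a rational factor. Boij and S\"oderberg \cite{BS1} conjectured that every pure diagram has a multiple which is a Betti diagram, and that the Betti diagram of a Cohen-Macaulay module is a positive combination of a chain of pure diagrams. They proved this in codimension one, and in codimension two for modules generated in one degree. Pure resolutions were constructed in characteristic zero by Eisenbud, Fl{\o}ystad and Weyman \cite{EFW}, the conjectures were proved in full by Eisenbud and Schreyer \cite{ES}, and the Cohen-Macaulay hypothesis was removed in \cite{BS2}.

Much less is known about the rational factor. The known constructions of pure resolutions usually give large multiples of the smallest integral diagram on the ray (see \cite{BHW} for a recent discussion). Eisenbud, Fl{\o}ystad and Weyman conjectured that \emph{every} sufficiently large integral point on a pure ray is a Betti diagram \cite[Conjecture 6.1]{EFW}, and they verified this for various degree sequences by comparing constructions. To our knowledge the conjecture has remained open. Erman \cite{Erman} showed that the semigroup of Betti diagrams in a bounded range of degrees is finitely generated but may miss infinitely many integral points of the cone. Eisenbud, Erman and Schreyer \cite[Theorem 1.3]{EES} showed that the first pure summand in the Betti diagram of a module of finite length is integral when it is sufficiently separated from the others. From this they obtained, for each prime $\ell$, a non-pure ray on which only every $\ell$-th integral point is a Betti diagram.

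We will prove the conjecture of Eisenbud, Fl{\o}ystad and Weyman over any field (Cor.~\ref{EFWCor}), and we will answer the same question for every ray of the cone, with no Cohen-Macaulay hypothesis (Thm.~\ref{Main}). Expand a diagram into a chain of pure diagrams, and cut the chain between consecutive degree sequences $d<d'$ whenever some shift $d_{i+1}$ is at most $d'_i$. We call the resulting partial sums \emph{blocks}. The blocks of a Betti diagram are always integral, and apart from finitely many points on each ray there is no other obstruction.

The necessity is proved in Section~\ref{Nec}. We use the pairing between free complexes and sheaves of Eisenbud and Schreyer \cite{ES} and Eisenbud and Erman \cite{EE} to reduce to vector bundles on a line. The sufficiency is proved in Section~\ref{Suf}, one prime at a time. As in \cite{ES}, the resolutions are direct images of twisted Koszul complexes, but we twist by a general map between sums of line bundles rather than by one line bundle. The idea of deducing maximal rank on cohomology, for large multiples, from the stability of a Kronecker representation was used by Coskun, Huizenga and Smith \cite{CHS} for kernel bundles on projective space. We use it through a theorem of Derksen and Makam \cite{DM}.

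We give no explicit bound for the exceptional points on a ray. These points can depend on the characteristic (see the introduction of \cite{ES}), and it remains open to describe them.

\section{The blocks of a diagram}

Let $R=k[x_1,\dots,x_n]$ be the standard graded polynomial ring over a field $k$. Modules are finitely generated and graded. A \emph{diagram} is a rational matrix $D=(D_{i,j})$ with finitely many non-zero entries. We call $i$ the \emph{column} and $j$ the \emph{degree} of an entry, and we put $S_D(t)=\sum_{i,j}(-1)^iD_{i,j}t^j$. The Betti diagram $\beta(M)$ has the entries $\dim_k\operatorname{Tor}_i^R(M,k)_j$.

\subsection{Pure diagrams}
A \emph{degree sequence} of length $p$, where $0\le p\le n$, is a sequence of integers $d=(d_0<\dots<d_p)$. We put $d_i=\infty$ for $i>p$ and order degree sequences termwise. The \emph{pure diagram} $\pi(d)$ has the non-zero entries
$$
\pi(d)_{i,d_i}=\prod_{0\le r\le p,\ r\ne i}\frac1{|d_r-d_i|},\qquad 0\le i\le p.
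$$
The diagram $D=\pi(d)$ satisfies the equations of Herzog and K\"uhl \cite{HK} of order $p$,
\begin{equation}\label{HKeq}
\sum_{i,j}(-1)^iD_{i,j}P(j)=0\quad\text{for all polynomials $P$ of degree less than $p$.}
\end{equation}
They say that $(1-t)^p$ divides $S_D(t)$. For $D=\pi(d)$ the quotient is positive at $t=1$.

Let $\cone$ be the cone of non-negative rational combinations of pure diagrams. We will use the following description of it.

\begin{thm}[\cite{ES,BS2}]\label{Cone}
Every Betti diagram lies in $\cone$, and every element of $\cone$ has a positive integer multiple which is a Betti diagram. Every non-zero $D\in\cone$ has a unique expansion
\begin{equation}\label{Expansion}
D=a_1\pi(d^1)+\dots+a_s\pi(d^s),\qquad a_r>0,\quad d^1<\dots<d^s.
\end{equation}
\end{thm}

\begin{dfn}
Two degree sequences $d\le d'$, where $d$ has length $p$, are \emph{linked} if $d'_i<d_{i+1}$ for $0\le i<p$. Cut the sum \eqref{Expansion} between each pair of consecutive terms whose degree sequences are not linked. The sums of the pieces are the \emph{blocks} of $D$.
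\end{dfn}

We can now state our main result.

\begin{thm}\label{Main}
Let $k$ be any field and let $D\in\cone$ be non-zero.
\begin{enumerate}
\item[a)] If $D$ is the Betti diagram of an $R$-module, then every block of $D$ has integer entries.
\item[b)] If every block of $D$ has integer entries, then $gD$ is the Betti diagram of an $R$-module for all sufficiently large integers $g$.
\end{enumerate}
In other words, if $D$ is the smallest point with integral blocks on a ray of $\cone$, then the non-zero Betti diagrams on this ray are all but finitely many of $D,2D,3D,\dots$.
\end{thm}

\begin{example}
Eisenbud and Schreyer \cite[\S1]{ES} consider the diagrams
$$
B_x=\begin{pmatrix}1&-&-&-&-&-\\-&10&16&x&-&-\\-&-&x&16&10&-\\-&-&-&-&-&1\end{pmatrix},
$$
where the entry $(i,j)$ is written in row $j-i$. The smallest integral pure diagrams of the types
$$
(0,2,3,4,6,8)<(0,2,3,5,6,8)<(0,2,4,5,6,8)
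$$
have the entries $(5,60,128,90,20,3)$, $(1,10,16,16,10,1)$ and $(3,20,90,128,60,5)$. They occur in $B_x$ with the coefficients $x/90$, $1-4x/45$ and $x/90$.

For $x=11$ there is one block, so all large integer multiples of $B_{11}$ are Betti diagrams. For $x=45/4$ the middle term disappears, and the other two are not linked. Hence no odd multiple of the integral diagram $4B_{45/4}$ is a Betti diagram, while all large even multiples are.
\end{example}

\begin{cor}\label{EFWCor}
Over any field, every sufficiently large integral point on the ray of a pure diagram is the Betti diagram of a Cohen-Macaulay module.
\end{cor}

\begin{proof}
A pure diagram has one block. If its degree sequence has length $p$, then a module with this diagram has projective dimension $p$, and its Hilbert series shows that it has codimension $p$.
\end{proof}

\begin{cor}
For a proper homogeneous ideal $I$, any two consecutive degree sequences in the expansion of $\beta(R/I)$ are linked.
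\end{cor}

\begin{proof}
Each block contributes a positive integer to $\sum_j\beta_{0,j}(R/I)=1$.
\end{proof}

\subsection{Linked sequences}
We say that $D\in\cone$ \emph{absorbs} a degree sequence $f$ if $KD-\pi(f)\in\cone$ for all large $K$. Clearly $D$ absorbs the sequences in its own expansion. The next lemma is a variant of the result on strictly quasipure resolutions in \cite{BS1}.

\begin{lemma}\label{Absorb}
If $D$ absorbs two linked sequences $d\le d'$, then it absorbs every $f$ with $f_i\in\{d_i,d'_i\}$ for all $i$.
\end{lemma}

\begin{proof}
Let $d$ have length $p$. Then $d'$ has length $p$ or $p-1$, and $f$ is a degree sequence. It is enough to show that $E=K(\pi(d)+\pi(d'))-\pi(f)$ lies in $\cone$ for large $K$. This diagram is non-negative, and the degrees in each column are smaller than those in the next. As long as all the columns $0,\dots,p$ are non-zero, we subtract the largest possible multiple of the pure diagram given by the minimal degrees. We end with a non-negative diagram $E_0$ in which one of these columns is zero. The coefficients of $S_{E_0}$ then have at most $p-1$ changes of sign.

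If $d'$ has length $p$, then $(1-t)^p$ divides $S_{E_0}$, and $E_0=0$ by Descartes' rule of signs.

If $d'$ has length $p-1$, then $S_E(t)/(1-t)^{p-1}$ is positive at $t=1$ for large $K$, and the subtractions do not change this value. By Descartes' rule, the non-zero columns of $E_0$ are $0,\dots,p-1$ or $1,\dots,p$. The argument of the first case now writes $E_0$ as a positive combination of pure diagrams of length $p-1$, moved one column to the right if the columns are $1,\dots,p$. The latter would make the value at $t=1$ negative. Hence $E_0\in\cone$.
\end{proof}

\subsection{Direct images}
Both parts of Theorem~\ref{Main} use the following standard construction. Complexes are indexed homologically.

\begin{lemma}\label{Push}
Let $Y$ be a projective variety, $S$ a graded polynomial ring, and $\cK$ a bounded complex of graded $S\otimes\cO_Y$-modules whose terms are finite sums of modules $S(-j)\otimes\cG$ with $\cG$ a line bundle. Then the \v Cech complex of $\cK$ is homotopy equivalent to a complex $C$ of graded free $S$-modules with
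$$
C_e=\bigoplus_r H^{r-e}(Y,\cK_r).
$$
The differential of $C$ strictly lowers $r$, and the component that lowers $r$ by one is induced, up to sign, by the differential of $\cK$.
\end{lemma}

\begin{proof}
The \v Cech complex of each $\cG$ is the direct sum of its cohomology and a contractible complex. Cancelling the contractible parts in the double complex gives $C$; see \cite[Lemma 3.5]{EFS}.
\end{proof}

Note that $C\otimes_Sk$ computes the hypercohomology of $\cK\otimes_Sk$. Also, if $\cK$ is exact in positive degrees over an open subset of $\operatorname{Spec}S$, then so is $C$.

\section{Integrality of the blocks}\label{Nec}

At a cut in the expansion of $\beta(M)$ there are two adjacent columns in which the lower part of the expansion is separated by degree from the upper part. Starting there, we will realize the lower part by free summands of the resolution, one column at a time.

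We begin with complexes on $\PP^1$. For a vector bundle $U$ on $\PP^1$, let $U^{<a}$ be the sum of its summands $\cO(-j)$ with $j<a$. In this section, brackets denote classes in $K_0(\PP^1)\otimes\mathbb Q$. They are determined by rank and degree.

\begin{lemma}\label{Line}
Let $(C,\partial)$ be a complex of vector bundles on $\PP^1$ which is exact at $C_1$, and let $Z=\ker(C_2\to C_1)$. Let $a\in\ZZ$ and $x\in\mathbb Q$, and let $C'_e$ denote a direct summand of $C_e$.
\begin{enumerate}
\item[a)] Assume that $\partial C'_2\subseteq C'_1$, that $C_2/C'_2$ is a sum of bundles $\cO(-j)$ with $j>a$, and that
$$[C_0^{<a}]+x[\cO(-a)]=[C'_1]-[C'_2]+[Z].$$
Then the image of $C'_1$ in $C_0/C_0^{<a}$ is isomorphic to $\cO(-a)^x$.
\item[b)] Assume that $\partial C'_1\subseteq C'_0$, that $C'_0$ is a sum of bundles $\cO(-j)$ with $j<a$, and that
$$[C_2^{<a}]+x[\cO(-a)]=[C'_1]-[C'_0]+[Z].$$
Then the kernel of $C_2\to C_1/C'_1$ contains $C_2^{<a}$, with quotient $\cO(-a)^x$.
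\end{enumerate}
\end{lemma}

\begin{proof}
After a twist, $a=1$. Suppose that a subsheaf $V$ of a bundle $U$ has $H^1(V)=0$ and $H^0(V)=H^0(U)$. Then $V$ contains $U^{<1}$, which is the subsheaf generated by global sections. The bundle $V/U^{<1}$ has no cohomology, so it is a sum of copies of $\cO(-1)$. We will apply this observation in both cases. The number of copies is then $x$, by comparing ranks.

a) Put $C''=C_2/C'_2$ and $T=C'_1/\partial C'_2$, and let $Z''$ be the image of $Z$ in $C''$. The given class equals $[T]+[Z'']$. Since $H^0(C'')=0$, taking Euler characteristics gives
$$
h^0(C_0)=h^0(T)-h^1(T)-h^1(Z'').
$$
The kernel $N$ of $T\to C_0$ lies in $\partial C_2/\partial C'_2\cong C''/Z''$. Hence
$$
h^0(T)-h^0(C_0)\le h^0(N)\le\dim\ker\bigl(H^1(Z'')\to H^1(C'')\bigr)\le h^1(Z'').
$$
It follows that $H^1(T)=0$ and that equality holds throughout. Thus $H^0(T)\to H^0(C_0)$ is surjective and $H^1(Z'')\to H^1(C'')$ is zero.

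A non-zero subsheaf of $C''$ has a non-zero map to a summand $\cO(-j)$ with $j\ge2$, and this map induces a surjection onto $H^1(\cO(-j))\ne0$. Therefore $Z''=0$ and $N\subseteq C''$. Since $H^0(T)\to H^0(T/N)$ is surjective and $H^1(T)=0$, we have $H^1(N)=0$, and the same argument gives $N=0$. Now apply the observation to $T\subseteq C_0$.

b) Let $V$ be the kernel in question and put $T=C'_0/\partial C'_1$. Since $V/Z\cong\ker(C'_1\to C'_0)$, we have $[V]=[C_2^{<1}]+x[\cO(-1)]+[T]$. The sheaf $T$ is globally generated, so
$$
h^0(V)-h^1(V)=h^0(C_2)+h^0(T).
$$
As $h^0(V)\le h^0(C_2)$, we get $T=0$, $H^1(V)=0$ and $H^0(V)=H^0(C_2)$. Now apply the observation to $V\subseteq C_2$.
\end{proof}

Let $k$ be algebraically closed, let $(F,\partial)$ be the minimal free resolution of $M$, and let $f$ be a degree sequence of length $p$. Assume that $\beta(M)=D'+D''$, where $D'$ and $D''$ are non-negative diagrams, $D'$ satisfies \eqref{HKeq} of order $p$, and
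$$
D'_{r,j}=0\ \text{ for } j>f_r,\qquad D''_{r,j}=0\ \text{ for } j<f_r.
$$
A graded free summand $F'_r$ of $F_r$ will be called \emph{adapted} if it has $D'_{r,j}$ generators of degree $j$ for each $j$. It then contains all elements of degree less than $f_r$.

\begin{lemma}\label{Step}
Let $0\le i\le p-2$.
\begin{enumerate}
\item[a)] If $F'_{i+2}$ and $F'_{i+1}$ are adapted and $\partial F'_{i+2}\subseteq F'_{i+1}$, then there is an adapted $F'_i$ with $\partial F'_{i+1}\subseteq F'_i$.
\item[b)] If $F'_{i+1}$ and $F'_i$ are adapted and $\partial F'_{i+1}\subseteq F'_i$, then there is an adapted $F'_{i+2}$ with $\partial F'_{i+2}\subseteq F'_{i+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b=i$ in case a) and $b=i+2$ in case b), and put $a=f_b$. Choose homogeneous bases of the $F_r$ that contain bases of the two given summands.

We first pass to a complex on $\PP^1$. Let $J=\{0,\dots,p\}\setminus\{i,i+1,i+2\}$ and $Y=\prod_{\rho\in J}\PP^1$. Put $Q=f_{i+2}-f_i$ and $L=\cO(Q,\dots,Q)$, and let $\cG$ be the line bundle of multidegree $(Qf_\rho-1)_{\rho\in J}$. By the K\"unneth formula, $H_j=H^*(Y,\cG\otimes L^{-j})$ is concentrated in degree $c(j)=\#\{\rho\in J\mid f_\rho<j\}$, and
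$$
\dim H_j=(-1)^{c(j)}P(j),\qquad P(t)=\prod_{\rho\in J}Q(f_\rho-t).
$$
For $s,s'\in H^0(L)^n$, substitute $\lambda s+\mu s'$ for the variables in $F$ and replace each $R(-j)$ by $k[\lambda,\mu](-j)\otimes\cG\otimes L^{-j}$.

For general $(s,s')$ the resulting complex is exact in positive degrees where $(\lambda,\mu)\ne0$. Indeed, in a local trivialization of $L$, the map $(s,s',\lambda,\mu,y)\mapsto\lambda s(y)+\mu s'(y)$ to $\operatorname{Spec}R$ is smooth there. So the pullback of $F$ is a resolution, and by generic flatness it remains one on the fibre over a general $(s,s')$. Lemma~\ref{Push} now gives a complex $C$ of bundles on $\PP^1$ which is exact in positive degrees. A basis element of $F_r$ of degree $j$ contributes $H_j\otimes\cO(-j)$ to $C_e$, where $e=r-c(j)$.

Assume that $H_j\neq0$. If $j\le f_r$, then $c(j)\le\#\{\rho\in J\mid\rho<r\}$, and if $j\ge f_r$, then $c(j)\ge\#\{\rho\in J\mid\rho\le r\}$. This gives the following two facts.
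\begin{itemize}
\item If $D'_{r,j}\ne0$, then $e\ge0$, and $r\le i+e$ when $e\le2$.
\item If $D''_{r,j}\ne0$, then $e\le2$, and $r\ge i+e$ when $e\ge0$.
\end{itemize}
Put $\gamma_e=\sum_{r-c(j)=e}D'_{r,j}\dim H_j\,[\cO(-j)]$. Then $\gamma_e=0$ for $e<0$ and $\gamma_e=[C_e]$ for $e\ge3$. Applying \eqref{HKeq} to $P(t)$ and $tP(t)$ gives $\sum(-1)^e\gamma_e=0$. By exactness this reads
$$
\gamma_0-\gamma_1+\gamma_2=[Z],\qquad Z=\ker(C_2\to C_1).
$$

For the two values of $e$ for which $F'_{i+e}$ is given, let $C'_e$ consist of the summands of $C_e$ with $r<i+e$ and those that come from $F'_{i+e}$. Then $[C'_e]=\gamma_e$. By the form of the differential in Lemma~\ref{Push}, the upper of these two bundles maps into the lower. For the remaining value $e=b-i$, the summands of $C_e$ with $r<b$ have $j<a$ and those with $r>b$ have $j>a$. Thus
$$
\gamma_e=[C_e^{<a}]+x[\cO(-a)],\qquad x=D'_{b,a}\dim H_a.
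$$
In case a) the summands of $C_2/C'_2$ have $j\ge f_{i+2}>a$, and in case b) the summands of $C'_0$ have $j\le f_i<a$. Hence Lemma~\ref{Line} applies.

We now translate its conclusion. In the map $C'_1\to C_0/C_0^{<a}$ of case a), the source has $r\le i+1$ and the target has $r\ge i$. In the map $C_2^{<a+1}\to C_1/C'_1$ of case b), the source has $r\le i+2$ and the target has $r\ge i+1$. So these maps are induced by
$$
\dbar\colon F'_{i+1}\to F_i/F_i^{<a}\qquad\text{and}\qquad\dbar\colon F_{i+2}^{<a+1}\to F_{i+1}/F'_{i+1},
$$
respectively, where $F_r^{<a}$ is generated by the elements of degree less than $a$. Let $U_j$ and $V_j$ be the spaces of generators of degree $j$ in the source and target of $\dbar$. The non-zero components $\dbar_{j,j'}$, from degree $j$ to degree $j'$, have $f_i\le j'<j\le f_{i+2}$, and $c(j)=i$ throughout this range. Substituting $s$ for the variables gives a linear map
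$$
\psi(s)\colon\bigoplus_{f_i\le j\le f_{i+2}}U_j\otimes H_j\longrightarrow\bigoplus_{f_i\le j'\le f_{i+2}}V_{j'}\otimes H_{j'}.
$$
For general $(s,s')$, both $\psi(s)$ and $\psi(s')$ have the generic rank. Lemma~\ref{Line} then gives a subspace $W$ of dimension $x$ with the following property. In case a), $W\subseteq V_a\otimes H_a$ is the image of both maps. In case b), $W\subseteq U_a\otimes H_a$ and both maps have kernel $W\oplus\bigoplus_{j<a}U_j\otimes H_j$. Fixing a general $s'$, we see that $W$ does not depend on the general element $s$. By continuity, for \emph{every} $s$ the image is contained in the stated space in case a), and the kernel contains the stated space in case b).

Take $s=(\xi_1\sigma,\dots,\xi_n\sigma)$, where $\xi\in k^n$ and $\sigma\in H^0(L)$ is a monomial. The components of $\psi(s)$ are $\dbar_{j,j'}(\xi)\otimes\sigma^{j-j'}$. As $\sigma$ varies, the maps $\sigma^{j-j'}\colon H_j\to H_{j'}$ have no common kernel and their images span $H_{j'}$. It is enough to check this on each factor $\PP^1$. On $H^0$ the maps are injective. Their images span, because the exponents of the monomials $\sigma^{j-j'}$ are spaced by $j-j'\le Q$, while the source has dimension at least $Q$. On $H^1$ the maps are transposes of maps of this kind.

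In case a) we conclude that $\dbar_{j,j'}=0$ for $j'>a$ and that $W\supseteq U^\circ\otimes H_a$, where $U^\circ\subseteq V_a$ is spanned by the images of all $\dbar_{j,a}(\xi)$. In case b) we conclude that $\dbar$ vanishes on $U_j$ for $j<a$ and that $W\subseteq U^\circ\otimes H_a$, where $U^\circ=U_a\cap\ker\dbar$. In both cases the opposite inclusion is clear from the definition of $\psi$. Hence $\dim U^\circ=D'_{b,a}$, and the summand of $F_b$ generated by $U^\circ$ and $F_b^{<a}$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main} a)]
We may assume that $k$ is algebraically closed. Let $f<f'$ be consecutive sequences in the expansion of $\beta(M)$ which are not linked, and let $p$ be the length of $f$. Let $D'$ be the sum of the terms up to and including that of $f$, and $D''$ the sum of the others. It is enough to show that $D'$ is integral.

There is a $\tau<p$ with $f_{\tau+1}\le f'_\tau$. For $r=\tau,\tau+1$ we have $f_r<f'_r$, so the summand $F'_r$ generated in degrees at most $f_r$ is adapted. Since $F$ is minimal and $F_\tau$ has no generators of degree strictly between $f_\tau$ and $f'_\tau$, we have $\partial F'_{\tau+1}\subseteq F'_\tau$. Repeated use of Lemma~\ref{Step} gives adapted summands in all the columns $0,\dots,p$, so these columns of $D'$ are integral. In the remaining columns $D'$ agrees with $\beta(M)$.
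\end{proof}

\section{Existence of modules}\label{Suf}

The positive integers $g$ for which $gD$ is a Betti diagram are closed under addition. They include all large integers as soon as they have no common prime factor. We therefore fix a prime $\ell$ and look for one such $g$ which is prime to $\ell$.

For $m\ge1$, let $\Lambda$ be the $\Zl$-module of rational polynomials of degree at most $m$ that map $\ZZ$ into $\Zl$. For a real vector $w=(w_1<\dots<w_m)$ and an integer $j$, put $c_w(j)=\#\{\nu\mid w_\nu<j\}$.

\subsection{A tower of projective lines}
We need a variety whose line bundles have cohomology like those on $(\PP^1)^m$, but whose Hilbert polynomials span $\Lambda$. We use a Bott tower in the sense of \cite{GK}.

Let $\epsilon_1,\dots,\epsilon_m$ be the standard basis of $\ZZ^m$ and put $\epsilon_0=0$. Give the coordinates $\xi_\nu,\eta_\nu$ of the $\nu$-th factor of $(\mathbb A^2\setminus0)^m$ the degrees $\epsilon_\nu-\epsilon_{\nu-1}$ and $\epsilon_\nu$. The quotient
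$$
X=(\mathbb A^2\setminus0)^m/\mathbb G_m^m
$$
is an iterated $\PP^1$-bundle, with a line bundle $\cO(a)$ for each $a\in\ZZ^m$. By the K\"unneth formula on $(\mathbb A^2\setminus0)^m$, the cohomology of $\cO(a)$ has a basis consisting of the Laurent monomials
\begin{equation}\label{Monomials}
\prod_{\nu=1}^m\xi_\nu^{y_\nu}\eta_\nu^{a_\nu+y_{\nu+1}-y_\nu}\qquad(y_{m+1}=0)
\end{equation}
in which, for each $\nu$, the two exponents are both non-negative or both negative. The cohomological degree is the number of negative pairs. We call these the \emph{monomials of} $\cO(a)$.

We say that a monomial of $\cO(a)$ \emph{divides} a monomial of $\cO(b)$ if they have the same negative pairs and their quotient has non-negative exponents. The quotient is then a map $\cO(a)\to\cO(b)$ which takes the first monomial to the second.

The bundle $\cO(\epsilon_\nu)$ is globally generated. This follows by induction, using $\eta_\nu$ and the products of $\xi_\nu$ with the sections of $\cO(\epsilon_{\nu-1})$. Counting the solutions of $0\le y_1\le\dots\le y_m\le t$ gives $\chi(\cO(t\epsilon_m))=\binom{t+m}m$.

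Since $\chi(\cO(a))$ is a polynomial in $a$, its residue modulo $\ell$ depends only on $a$ modulo some power $\ell^\kappa$. Let $q$ tend to infinity through the multiples of $\ell^\kappa$, and put
$$
Q=(Q_1,\dots,Q_m)=(q^m,\dots,q^2,q+1),\qquad L=\cO(Q).
$$
Then $L$ is globally generated. For a bundle $A$ we write $\chi_A(t)=\chi(A\otimes L^{-t})\in\Lambda$. Let $w_1<\dots<w_m$ be real numbers, none of them an integer. A line bundle $\cO(a)$, depending on $q$, has \emph{type} $w$ if $a_\nu/Q_\nu\to w_\nu$ for all $\nu$.

\begin{lemma}\label{Tower}
Let $A$ and $B$ have types $w$ and $w'$, and let $j\in\ZZ$. The following holds for large $q$.
\begin{enumerate}
\item[a)] The cohomology of $A\otimes L^{-j}$ is concentrated in degree $c_w(j)$. Furthermore, $\chi_A(t)/\prod Q_\nu$ tends to $\prod(w_\nu-t)$.
\item[b)] Assume that $w_\nu<w'_\nu$ for all $\nu$ and that $c_w(j)=c_{w'}(j)$. If a set contains the fraction $\theta$ of the monomials of $B\otimes L^{-j}$, then at least the fraction $\theta$ of the monomials of $A\otimes L^{-j}$ divide some member of the set.
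\item[c)] There are $m+1$ line bundles of type $w$ whose polynomials $\chi$ form a basis of $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the exponents in \eqref{Monomials} for $A\otimes L^{-j}$ in the order $y_m,\dots,y_1$. By induction $y_{\nu+1}=O(Q_{\nu+1})=o(Q_\nu)$. Hence, uniformly in the earlier choices, the $\nu$-th pair is negative precisely when $w_\nu<j$, and $y_\nu$ runs through an interval of $(1+o(1))|w_\nu-j|Q_\nu$ integers. This proves a), since a polynomial of degree at most $m$ is determined by $m+1$ values.

For b) it is enough to couple the uniform distributions on the two sets of monomials in such a way that the first monomial always divides the second. We use the triangular coupling of Knothe and Rosenblatt, again in the order $y_m,\dots,y_1$. Given the earlier choices, each possible value of $y_\nu$ for $A$ has probability $(1+o(1))/(|w_\nu-j|Q_\nu)$, and similarly for $B$. The numbers $w_\nu-j$ and $w'_\nu-j$ are different and have the same sign. So for large $q$, each point of the shorter interval is more likely than each point of the longer one.

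Couple these two distributions in the order-preserving way. Then the distance to either endpoint in the shorter interval is at most the corresponding distance in the longer one. For a non-negative pair, the two distances are the two exponents, and the shorter interval belongs to $A$. For a negative pair, they are $-1$ minus the exponents, and the shorter interval belongs to $B$. In both cases the exponents for $A$ are at most those for $B$, as required.

For c), choose for each $i=0,\dots,m$ a bundle $\cO(a)$ of type $w$ with $a\equiv i\epsilon_m$ modulo $\ell^\kappa$. As $Q\equiv\epsilon_m$, its polynomial is congruent to $\binom{i-t+m}m$ modulo $\ell\Lambda$. These binomials form a basis of $\Lambda$, and we conclude by Nakayama's lemma.
\end{proof}

\subsection{General maps between sums of line bundles}
We will use the following result of Derksen and Makam \cite[Theorem 1.8]{DM}. Their hypothesis is that the maps are not in the null cone, which is equivalent to the one below by King's criterion \cite{King}.

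\begin{thm}[\cite{DM}]\label{Blowup}
Let $U$ and $V$ be vector spaces of the same finite dimension over an algebraically closed field. Let $\mathcal X\subseteq\operatorname{Hom}(U,V)$ be a subspace such that $\dim\mathcal XU'\ge\dim U'$ for all subspaces $U'\subseteq U$. Then $\mathcal X\otimes\operatorname{Mat}_{g\times g}$ contains an isomorphism $U^g\to V^g$ for every $g\ge\dim U$.
\end{thm}

Fix an integer $N>n$. For a polynomial $G$ and a function $c\colon\ZZ\to\ZZ$, let $[G]_c$ be the diagram with the entry
$$
(-1)^{c(j)}\binom NjG(j)\quad\text{in position }(j-c(j),j),\qquad 0\le j\le N,
$$
and zeros elsewhere. If $P=\prod(z_\nu-t)$, then $[P]_{c_z}$ is non-negative, and we denote it simply by $[P]$.

\begin{prop}\label{Construct}
Let $k$ be infinite. For $r=1,\dots,\omega$, let $P_r=\prod_\nu(z^r_\nu-t)$ have rational roots $z_1^r<\dots<z_m^r$, put $c_r=c_{z^r}$, and let $G_r\in\Lambda$. Assume that $z^1\le\dots\le z^\omega$ termwise. Assume also that, for all large $K$, the diagrams
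$$
E_\rho=\sum_{r\le\rho}[KP_r+G_r]_{c_r},\qquad 1\le\rho\le\omega,
$$
are non-negative and $E_\omega$ is zero outside the columns $0,\dots,n$. Then for all sufficiently large and divisible $K$ there is a positive integer $u$, prime to $\ell$, such that $uE_\omega$ is the Betti diagram of an $R$-module.
\end{prop}

\begin{proof}
We first choose the line bundles. For a small rational $\delta>0$, put
$$
P_r^A=2P_r-\delta\,\frac{dP_r}{dt},\qquad P_r^B=P_r-\delta\,\frac{dP_r}{dt}.
$$
Their roots are $z_\nu^r+\delta/2+O(\delta^2)$ and $z_\nu^r+\delta+O(\delta^2)$. Hence the two root vectors have neighbourhoods $\mathcal U_r$ and $\mathcal V_r$, consisting of types $w$ with $c_w=c_r$, such that
\begin{equation}\label{Order}
w_\nu<w'_\nu\ \text{ for all $\nu$, whenever } w\in\mathcal U_r,\ w'\in\mathcal V_{r'}\text{ and } r\le r'.
\end{equation}
The positive multiples of the polynomials $\prod(w_\nu-t)$ with $w\in\mathcal U_r$ form a neighbourhood of $P_r^A$ among the real polynomials of degree at most $m$. This neighbourhood contains a basis in which $P_r^A$ has positive coordinates. By Lemma~\ref{Tower} a), for large $q$ we can therefore write $P_r^A$ as a positive rational combination of the polynomials $\chi$ of $m+1$ line bundles with types in $\mathcal U_r$. The same holds for $P_r^B$ and $\mathcal V_r$. Since these polynomials form a basis, we may also include in the expression for $P_r^A$, with small positive coefficients, the bundles of Lemma~\ref{Tower} c) for a type in $\mathcal U_r$. Fix $q$ so large that Lemma~\ref{Tower} applies to these finitely many bundles for $0\le j\le N$.

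For large and divisible $K$, both $KP_r^A+G_r$ and $KP_r^B$ are now combinations with positive coefficients in $\Zl$. Clearing denominators by an integer $v$ prime to $\ell$, we get direct sums $A_r$ and $B_r$ of the chosen bundles with
$$
\chi_{A_r}-\chi_{B_r}=v(KP_r+G_r).
$$
Put $A=\bigoplus A_r$ and $B=\bigoplus B_r$.

We claim that for all large $g$, a general map $A^g\to B^g$ induces surjections
\begin{equation}\label{Onto}
H^c(A^g\otimes L^{-j})\longrightarrow H^c(B^g\otimes L^{-j})
\end{equation}
for all $c$ and all $0\le j\le N$. These are finitely many open conditions, so we may fix $c$ and $j$ and work over $\overline k$.

Put $\alpha_r=h^c(A_r\otimes L^{-j})$ and $\beta_r=h^c(B_r\otimes L^{-j})$. Then $\binom Nj\sum_{r\le\rho}(\alpha_r-\beta_r)$ is the entry of $vE_\rho$ in position $(j-c,j)$, so these partial sums are non-negative. The spaces $U=H^c(A\otimes L^{-j})$ and $V_0=H^c(B\otimes L^{-j})$ have bases formed by the monomials of the line bundle summands. We call a basis element of $U$ and one of $V_0$ \emph{neighbours} if the first divides the second.

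Consider a set of basis elements of $V_0$. Let $\theta_r$ be the largest fraction that it contains of the monomials of a line bundle summand of $B_{r'}\otimes L^{-j}$ with $r'\ge r$. The set has at most $\sum\theta_r\beta_r$ elements. By \eqref{Order} and Lemma~\ref{Tower} b), it has at least $\sum\theta_r\alpha_r$ neighbours. Since $\theta_1\ge\dots\ge\theta_\omega\ge0$, summation by parts gives $\sum\theta_r(\alpha_r-\beta_r)\ge0$. By Hall's theorem, the basis elements of $V_0$ can be matched with distinct neighbours.

Add a space $V_1$ with one basis vector for each unmatched basis element of $U$, and put $V=V_0\oplus V_1$. Let $\mathcal X$ be the sum of $\operatorname{Hom}(U,V_1)$ and the image of $\operatorname{Hom}(A,B)$ in $\operatorname{Hom}(U,V_0)$. Each basis element of $U$ is mapped to its partner in $V$ by some element of $\mathcal X$.

Consider the torus that scales the coordinates $\xi_\nu,\eta_\nu$, the summands of $A$ and $B$, and the basis of $V_1$. It preserves $\mathcal X$, and its weight spaces in $U$ and in $V$ are spanned by single basis elements. The pairs of subspaces $(U',V')$ with $\mathcal XU'\subseteq V'$ and $\dim V'<\dim U'$ form a projective scheme on which the torus acts. If it were non-empty, Borel's fixed point theorem would give such a pair spanned by basis elements, contradicting the matching. Thus Theorem~\ref{Blowup} applies and proves the claim.

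Choose a large $g$ prime to $\ell$ and a general map $A^g\to B^g$ over $k$. We view it as a complex in the degrees $0$ and $-1$. Let $S$ be the coordinate ring of $H^0(L)^N$. Since $L$ is globally generated, the universal section of $L^{\oplus N}$ on $\operatorname{Spec}S\times X$ vanishes along a subbundle of codimension $N$. Hence its Koszul complex, with the terms $\bigwedge^jk^N\otimes S(-j)\otimes L^{-j}$, is exact in positive degrees. So is its tensor product $\cK$ with $A^g\to B^g$.

Let $F$ be the minimal complex homotopy equivalent to the complex that Lemma~\ref{Push} associates to $\cK$. It is also exact in positive degrees. The Koszul differential vanishes in $\cK\otimes_Sk$. Since the maps \eqref{Onto} are surjective, the number of generators of $F_{j-c}$ of degree $j$ is therefore $\binom Nj$ times the dimension of the kernel of \eqref{Onto}. This is the corresponding entry of $gvE_\omega$.

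In particular $F$ has no terms in negative degrees. It is thus the minimal free resolution of an $S$-module with Betti diagram $gvE_\omega$ and projective dimension at most $n$. By the Auslander-Buchsbaum formula, we can divide by a regular sequence of $\dim S-n$ linear forms and get an $R$-module with the same Betti diagram.
\end{proof}

\subsection{Diagrams with one block}
It remains to find polynomials $P_r$ and $G_r$ for a given diagram. We will let the roots of $P_r$ follow the chain of degree sequences, passing one integer at a time.

\begin{proof}[Proof of Theorem~\ref{Main} b)]
By taking direct sums, we may assume that $D$ is integral and has one block. We have to find $g$ prime to $\ell$ such that $gD$ is a Betti diagram.

We may also assume that $k$ is infinite. Indeed, if $k$ is finite, we pass to the union of its extensions whose degrees are powers of a fixed prime different from $\ell$. A module over this field is defined over one of the finite extensions. Restriction of scalars multiplies its Betti diagram by the degree of that extension, which is prime to $\ell$.

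After a shift, $D$ lives in the degrees $0,\dots,N$, where $N>n$ and $N+1$ is a power of $\ell$. Then all the numbers $\binom Nj$ are prime to $\ell$. Let $p_0$ be the length of the last sequence in \eqref{Expansion}, and put $m=N-p_0$.

\emph{The chain.} Refine the chain in \eqref{Expansion} by passing from each $d^r$ to $d^{r+1}$ one entry at a time. Consecutive members of the refined chain are linked, and $D$ absorbs all members by Lemma~\ref{Absorb}.

Moreover, $D$ absorbs all truncations $f|_p=(f_0,\dots,f_p)$ of members $f$ with $p\ge p_0$. To see this, let $f'$ be the successor of $f$ and let $p$ be less than the length of $f$. Then $f|_{p+1}\le f'|_p$ are linked, and each entry of $f|_p$ comes from one of them. The assertion follows from Lemma~\ref{Absorb}, by descending induction along the chain and on $p$.

\emph{The polynomials $P_r$.} For a member $f$ of length $p$, let $P_f=\prod(z-t)$, where $z$ runs through the $m$ elements of $\{0,\dots,m+p\}\setminus\{f_0,\dots,f_p\}$. The non-zero entries of $[P_f]$ are
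$$
[P_f]_{i,f_i}=N!\,\pi(f)_{i,f_i}\prod_{z=N+1}^{m+p}(z-f_i).
$$
The product has $p-p_0$ factors. Multiplying the entries of degree $j$ in $\pi(f)$ by $z-j$ gives $(z-f_p)\pi(f)+\pi(f|_{p-1})$. Hence $[P_f]$ is a non-negative combination of the pure diagrams of the truncations above.

Let $f<f'$ be consecutive members, differing in position $i$. Put $\alpha=f_i$. Put $\gamma=f'_i$ if this is finite, and $\gamma=m+i$ otherwise. Then $P_{f'}=(\alpha-t)P^\circ$ and $P_f=(\gamma-t)P^\circ$, where $P^\circ$ vanishes at all integers strictly between $\alpha$ and $\gamma$. We join them by the polynomials
$$
(z-t)P^\circ,\qquad z=\alpha,\ \alpha+\tfrac12,\ \alpha+\tfrac32,\ \dots,\ \gamma-\tfrac12,\ \gamma.
$$
Each has simple roots and is a convex combination of $P_{f'}$ and $P_f$. Its diagram is the same combination of $[P_{f'}]$ and $[P_f]$.

Doing this from the top of the chain to the bottom gives polynomials $P_1,\dots,P_\omega$ with increasing root vectors. (If the chain has a single member $f$, we take $P_1=P_f$.) On $\{0,\dots,N\}$, the functions $c_r$ and $c_{r+1}$ either agree, or differ at a single integer $j_r$, where $c_{r+1}(j_r)=c_r(j_r)-1$. Put $D^*=\sum_r[P_r]$. Since $D$ absorbs the truncations, there is a positive integer $K'$ with
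\begin{equation}\label{Interior}
K'D-D^*\in\cone.
\end{equation}

\emph{The polynomials $G_r$.} Define
$$
G(j)=(-1)^j\binom Nj^{-1}\sum_i(-1)^iD_{i,j}\in\Zl,\qquad 0\le j\le N.
$$
The equations \eqref{HKeq} of order $p_0$ impose $p_0$ independent conditions on this function. They hold for all polynomials of degree at most $m$, since the $N$-th difference of a polynomial of degree less than $N$ is zero. By counting dimensions, $G$ is such a polynomial. Its values at $0,\dots,m$ lie in $\Zl$, so $G\in\Lambda$.

We will take $G_r=T_{r-1}-T_r$, where $T_0=G$, $T_\omega=0$, and the other $T_r\in\Lambda$ are to be chosen. Then
\begin{equation}\label{Telescope}
\sum_{r\le\rho}[G_r]_{c_r}=[G]_{c_1}+\sum_{r<\rho}\bigl([T_r]_{c_{r+1}}-[T_r]_{c_r}\bigr)-[T_\rho]_{c_\rho}.
\end{equation}
We say that the positions $(j-c_r(j),j)$ are \emph{visited} at step $r$. In each degree, the visited column increases with $r$ in steps of at most one. Every non-zero position of $D$ is visited at some step.

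The $r$-th difference in \eqref{Telescope} is zero unless $j_r$ exists. In that case it has the same entry $\pm\binom N{j_r}T_r(j_r)$ in the two positions of degree $j_r$ that are visited at steps $r$ and $r+1$, and it has no other entries. On the other hand, $D-[G]_{c_1}$ has entries in $\Zl$, is supported on the visited positions, and has alternating sum zero in each degree. It is therefore a $\Zl$-combination of such pairs of equal entries. So we can prescribe the values $T_r(j_r)\in\Zl$ in such a way that
$$
\sum_{r\le\omega}[G_r]_{c_r}=D.
$$

With these values fixed, all terms on the right of \eqref{Telescope} except the last are determined. For $\rho<\omega$, we choose $T_\rho$ so that \eqref{Telescope} is non-negative in each position $(j-c_\rho(j),j)$ with $P_\rho(j)=0$ and $j\ne j_\rho$. There are at most $m$ such $j$. So this can be done by adding to a constant a large multiple of an integer polynomial of degree at most $m$ which has suitable signs at these $j$ and vanishes at $j_\rho$, when $j_\rho$ exists.

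We now check the hypotheses of Proposition~\ref{Construct}. We have $E_\omega=KD^*+D$, which is non-negative and lives in the columns $0,\dots,n$. Consider an entry of $E_\rho$ with $\rho<\omega$. If its position has not yet been visited, the entry is zero. If the position is not visited after step $\rho$, the entry agrees with that of $E_\omega$. Otherwise the position is $(j-c_\rho(j),j)$ with $j\ne j_\rho$. If $P_\rho(j)\ne0$, the entry is positive for large $K$, since all $[P_r]$ are non-negative. If $P_\rho(j)=0$, it is non-negative by the choice of $T_\rho$.

Hence, for large and divisible $K$, the diagram $u(KD^*+D)$ is a Betti diagram for some $u$ prime to $\ell$. By \eqref{Interior} and Theorem~\ref{Cone}, we may assume that $K(K'D-D^*)$ is a Betti diagram too, and that $\ell$ divides $K$. Then
$$
u(KD^*+D)+uK(K'D-D^*)=u(KK'+1)D
$$
is a Betti diagram, and $u(KK'+1)$ is prime to $\ell$.
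\end{proof}

\end{document}
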